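# The Optimal Restricted Isometry Constant of High-Dimensional Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** The restricted isometry constant $\delta_k$ extends the coherence of a matrix from pairs of columns to sets of $k$ columns. We determine the minimum of $\delta_k$ over all real $n\times p$ matrices, up to a factor $1+o(1)$, when $n/p$ stays below a constant less than one, $p/k\to\infty$, and $k$ exceeds a fixed power of $\log(p/k)$. There are three regimes, according as $k\log(p/k)/n$ tends to $0$, to $\beta\in(0,\infty)$, or to $\infty$. In the first, the minimum is asymptotic to $2\sqrt{(1/n-1/p)\,k\log(p/k)}$. In the second, it tends to $(\lambda_+-\lambda_-)/(\lambda_++\lambda_-)$, where $\lambda_\pm$ are the roots of $\lambda-1-\log\lambda=2\beta$. In the third, it tends to $1$. Random matrices attain these values, so no design improves on them even by a constant factor. As consequences we obtain the exact asymptotic number of measurements needed for the restricted isometry property, and laws of large numbers for the sparse eigenvalues of sample correlation matrices.

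## 1 Introduction

Compressed sensing and sparse regression call for $n\times p$ matrices, with $p$ much larger than $n$, in which every small set of columns is nearly orthonormal. Call a vector $k$-sparse if it has at most $k$ nonzero entries. For a symmetric matrix $M$, let $\overline\lambda_k(M)$ and $\underline\lambda_k(M)$ be the maximum and minimum of $x^TMx$ over $k$-sparse unit vectors. The restricted isometry constant of Candès and Tao (2005) is
$$\delta_k(A)=\max\{\overline\lambda_k(A^TA)-1,\ 1-\underline\lambda_k(A^TA)\}.$$

When the columns have unit length, $\delta_2$ is the coherence. Cai and Jiang (2012) found its limiting laws for independent spherically distributed columns. It is asymptotic to $2\sqrt{(\log p)/n}$ if $(\log p)/n\to0$, tends to $\sqrt{1-e^{-4\beta}}$ if $(\log p)/n\to\beta$, and tends to $1$ if $(\log p)/n\to\infty$. One motivation for their work was the construction of measurement matrices. Here we study the underlying design problem, which is to evaluate
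$$\delta^*=\delta^*(n,p,k)=\inf\{\delta_k(A):A\in\mathbb R^{n\times p}\}.$$

Earlier results are of three kinds.

**(a) Upper bounds from random matrices.** Gaussian matrices give $\delta^*\le C\sqrt{k\log(ep/k)/n}$; see Candès and Tao (2005) and Baraniuk et al. (2008). Blanchard, Cartis and Tanner (2011) and Bah and Tanner (2010, 2014) gave explicit bounds.

**(b) Exact asymptotics for random matrices.** Cai, Jiang and Li (2021) showed that the extreme sparse eigenvalues in the Gaussian case are $1\pm(2+o_P(1))\sqrt{k(\log p)/n}$, under conditions that include $k=o((\log p)^{1/3}/\log\log p)$. See Dong et al. (2026) for recent work on extreme principal minors.

**(c) Lower bounds for all matrices.** Welch (1974) bounded the coherence from below. For general $k$, a small value of $\delta_k$ requires $n\ge ck\log(ep/k)$ and, if $p\ge Cn$, also $n\ge ck/\delta_k^2$; see Foucart and Rauhut (2013, Chapters 6 and 10). Sarvotham and Baraniuk (2011) asked for the performance of the best matrix and gave converse and achievability bounds.

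These results leave open whether random matrices are optimal. We show that they are, including the leading constant, once $k$ is polylogarithmically large. Put
$$\ell=\log(p/k),\qquad \beta_n=k\ell/n.$$
The number of supports is $e^{(1+o(1))n\beta_n}$, which leads to three regimes:

1. the *sub-exponential case*, $\beta_n\to0$;
2. the *exponential case*, $\beta_n\to\beta\in(0,\infty)$;
3. the *super-exponential case*, $\beta_n\to\infty$.

Our upper bounds are standard union bounds. The new part is the matching lower bound for an arbitrary matrix. We prove it by constructing a random sparse vector whose coordinates are drawn successively from measures that evolve as martingales. The restricted isometry property itself supplies the estimates that control this evolution.

Section 2 states the results and Section 3 gives applications. Section 4 describes the main tool. Section 5 discusses related ideas and the remaining cases, and Section 6 contains the proofs.

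## 2 Optimal Restricted Isometry Constants

All matrices are real. Limits are taken along a sequence of triples $(n,p,k)$ satisfying the following condition.

**Assumption (A).** $\ell\to\infty$ and $k/\ell^{12}\to\infty$.

For example, (A) holds whenever $(\log p)^{13}\le k=o(p)$.

### 2.1 Arbitrary Matrices

**Theorem 1 (Sub-Exponential Case).** *Assume (A), $\beta_n\to0$ and $\limsup n/p<1$. Then*
$$\delta^*\sim2\sqrt{\Big(\frac1n-\frac1p\Big)\,k\log\frac pk}.$$
*This value is attained asymptotically, with probability tending to one, by $\sqrt{p/n}$ times the first $n$ rows of a Haar orthogonal matrix.*

The factor $\sqrt{1/n-1/p}$ is asymptotically the Welch bound. Theorem 1 thus gives its sharp counterpart for sets of $k$ columns. The lower bound follows from a statement about all symmetric matrices.

**Theorem 2.** *Assume (A). Uniformly over symmetric $p\times p$ matrices $M$,*
$$\overline\lambda_k(M)-\underline\lambda_k(M)\ge(4-o(1))\,\mu\sqrt{k\ell},\qquad\text{where }\ \mu^2=\frac1{p^2}\sum_{i\ne j}M_{ij}^2 .$$

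For $\beta>0$, let $\lambda_-(\beta)<1<\lambda_+(\beta)$ be the positive roots of
$$\lambda-1-\log\lambda=2\beta .$$

**Theorem 3 (Exponential Case).** *Assume (A) and $\beta_n\to\beta\in(0,\infty)$.*

*(i) Every sequence of nonzero $n\times p$ matrices $A$ satisfies*
$$\limsup\frac{\underline\lambda_k(A^TA)}{\overline\lambda_k(A^TA)}\le\frac{\lambda_-(\beta)}{\lambda_+(\beta)} .$$

*(ii) We have*
$$\delta^*\to\delta(\beta):=\frac{\lambda_+(\beta)-\lambda_-(\beta)}{\lambda_+(\beta)+\lambda_-(\beta)} .$$
*A suitably scaled Gaussian matrix attains this limit in probability.*

The function $\delta(\beta)$ increases continuously from $0$ to $1$. As $\beta\to0$ it is asymptotic to $2\sqrt\beta$, in agreement with Theorem 1.

**Corollary 2.1 (Super-Exponential Case).** *If (A) holds and $\beta_n\to\infty$, then $\delta^*\to1$.*

### 2.2 Random Matrices

The deterministic lower bounds also identify both sparse eigenvalues in the model of Cai and Jiang (2012).

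**Theorem 4.** *Assume (A), $p/n\to\infty$ and $\beta_n\to\beta\in[0,\infty)$. Let $X_1,\dots,X_p\in\mathbb R^n$ be independent, spherically distributed and almost surely nonzero. Let $\Psi$ be their Pearson correlation matrix, or the Gram matrix of the vectors $X_j/\|X_j\|$. Then*
$$\frac{\overline\lambda_k(\Psi)-1}{\lambda_+(\beta_n)-1}\to1,\qquad\frac{1-\underline\lambda_k(\Psi)}{1-\lambda_-(\beta_n)}\to1$$
*in probability. The same holds for $\Psi=A^TA$ when $A$ has independent $N(0,1/n)$ entries.*

## 3 Applications

The first application is the number of measurements required in compressed sensing.

**Corollary 3.1.** *Assume (A) and fix $\delta\in(0,1)$. The least $n$ for which some $n\times p$ matrix has $\delta_k\le\delta$ is asymptotic to*
$$\frac{2k\log(p/k)}{\lambda-1-\log\lambda},\qquad\text{where }\ \lambda=\frac{1-\delta}{2\delta}\log\frac{1+\delta}{1-\delta}.$$

For instance, Cai and Zhang (2014) proved that $\delta_{2s}<1/\sqrt2$ guarantees recovery of all $s$-sparse vectors by $\ell_1$ minimization. By Corollary 3.1, the least number of rows with which this condition can hold is
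$$(10.73\ldots+o(1))\,s\log(p/s).$$
For comparison, when $\log p=o(n)$ and $p/n\to\infty$, Gaussian matrices recover all such vectors from about $2e\,s\log(p/n)$ measurements (Donoho and Tanner (2009)). The condition therefore costs a factor of almost two, and no choice of matrix removes this cost.

The second application is testing for independence. Sparse eigenvalues are natural statistics against alternatives in which $k$ variables share a factor (Berthet and Rigollet (2013)). Consider the test that rejects when
$$\overline\lambda_k(\Psi)>1+c\,(\lambda_+(\beta_n)-1).$$
In the setting of Theorem 4, its size tends to $0$ if $c>1$ and to $1$ if $c<1$.

## 4 Technical Tool: Sparse Vectors with Prescribed Second Moments

For a $p\times p$ matrix $M$, let $\|M\|_{[k]}$ be the largest operator norm of a submatrix, not necessarily principal, with at most $k$ rows and $k$ columns.

**Proposition 4.1.** *Assume (A). Fix a continuously differentiable $g:[0,1]\to\mathbb R$ with*
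$$\int_0^1(1-s)g(s)^2\,ds<2. \tag{4.1}$$
*Let $K$ and $M$ be sequences of $p\times p$ matrices, with $M$ symmetric, such that*
$$\|K\|_{[k]}+\|M\|_{[k]}=O(1),\qquad\max_i\sum_jK_{ij}^2\le\frac p{k\ell}. \tag{4.2}$$
*Set*
$$B_s=I+(1-s)g(s)\frac{k\ell}{p}K,\qquad\mathcal E=\frac1p\int_0^1\operatorname{tr}(B_s^TMB_s)\,ds .$$
*There is a random $k$-sparse vector $x$ with $E\|x\|^2=1+o(1)$ and $E\,x^TMx=\mathcal E+o(1)$. Consequently,*
$$\underline\lambda_k(M)-o(1)\le\mathcal E\le\overline\lambda_k(M)+o(1). \tag{4.3}$$

The vector has the form $x=\sum_{t=1}^k\xi_tJ_t$, where each $J_t$ is a signed coordinate vector or zero. After drawing $J_t$, we tilt the laws of all later draws using the matrix $K$.

Each law may concentrate from $p$ candidates down to somewhat more than $k$, so it can spend entropy almost $\ell$. Condition (4.1) expresses this budget. Later draws receive more tilts, and we compensate by giving them smaller coefficients $\xi_t$.

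The difficulty is that the tilted laws are nearly singular with respect to the uniform law, so they might concentrate on atypical parts of $K$ and $M$. We rule this out by showing that three multilinear forms in these laws are nearly conserved in expectation.

## 5 Discussions

Some lower bound on $k$ is necessary. For $n$ the square of a prime and $p=n^{3/2}$, the matrices of DeVore (2007) have $\delta_k\le2(k-1)/\sqrt n$. If $k=o(\log p)$, this is of smaller order than the value in Theorem 1. For these dimensions, algebraic constructions therefore lose their advantage at a polylogarithmic value of $k$. We have not optimized the exponent $12$.

Our results do not determine the optimal coherence, which is the case $k=2$; see Alon (2009) for that problem. They also do not cover bounded $p/k$, or the rate of convergence in Corollary 2.1.

Theorem 2 is a spectral relative of the discrepancy bounds for graphs in Erdős and Spencer (1974), and its constant is sharp. Indeed, if $M$ has zero diagonal and independent random signs above it, Hoeffding's inequality gives $P(|x^TMx|>r)\le2e^{-r^2/4}$ for unit $x$, and Lemma 6.2 below applies.

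Linear tilts of measure-valued martingales come from stochastic localization (Eldan (2013), Chen and Eldan (2022)). The function $\Gamma_s$ in the proof of Theorem 3 is the covariance profile of the Föllmer process with a Gaussian target. Sequential selection has been used for random matrices by Gamarnik and Li (2018), and the lower bound of Cai, Jiang and Li (2021) is also constructive. Our removal of columns of large leverage is related to Dunagan and Vempala (2004).

## 6 Proofs

### 6.1 Technical Results

Let $\Omega=\{\pm e_1,\dots,\pm e_p\}$, and write $M_{ac}=a^TMc$ for $a,c\in\Omega$. Given $\omega\in(0,1/2]$, call $\pi:\Omega\to[0,\omega]$ *admissible* if $|\pi|:=\sum_a\pi(a)\le k$. Put $\|f\|_\pi^2=\sum_a\pi(a)f(a)^2$.

Let $N(M)$ be the least number such that
$$\|M_{a\,\cdot}\|_\pi\le N(M),\qquad\|M_{\cdot\,a}\|_\pi\le N(M),$$
$$\Big|\sum_{a,c}\pi(a)\pi'(c)f(a)M_{ac}f'(c)\Big|\le N(M)\|f\|_\pi\|f'\|_{\pi'} \tag{6.1}$$
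for all admissible $\pi,\pi'$, all $a\in\Omega$ and all functions $f,f'$. The functional $N$ satisfies the triangle inequality.

**Lemma 6.1.**

*(i) $N(M)\le4\|M\|_{[k]}$.*

*(ii) Suppose $\|M\|_{[k]}\le D\le\gamma\sqrt k$. Let $M'$ be obtained by setting to zero all entries of absolute value greater than $\gamma$. Then $N(M-M')\le\max\{\sqrt{2\omega}\,D,\ 2\omega D^2/\gamma\}$.*

*(iii) If $M$ is symmetric and $k\ge2$, then $\|M\|_{[k]}\le3\max\{|\overline\lambda_k(M)|,|\underline\lambda_k(M)|\}$.*

**Proof.** (i) The numbers $\pi(e_j)+\pi(-e_j)$ are at most $2\omega\le1$ and have sum at most $k$. Hence $\|M_{a\,\cdot}\|_\pi^2$ is at most the sum of the $k$ largest squared entries of a row, which is at most $\|M\|_{[k]}^2$. The same holds for columns.

The sum in (6.1) equals $v^TMv'$, where $v=\sum_a\pi(a)f(a)a$ and $v'$ is defined similarly. By Cauchy–Schwarz,
$$\|v\|\le\sqrt{2\omega}\,\|f\|_\pi,\qquad\|v\|_1\le\sqrt k\,\|f\|_\pi. \tag{6.2}$$
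Order the coordinates of $v$ by decreasing magnitude and split them into blocks of size $k$. The Euclidean norms of the blocks sum to at most $\|v\|+\|v\|_1/\sqrt k\le2\|f\|_\pi$. Doing the same for $v'$ proves (i).

(ii) Each row and column of $M-M'$ has fewer than $k$ nonzero entries. Their squares therefore sum to at most $D^2$, and their absolute values sum to at most $D^2/\gamma$. The first fact bounds the weighted row and column norms. The second gives $\|M-M'\|\le D^2/\gamma$, and (6.2) completes the proof.

(iii) Split the rows and the columns of a submatrix into three groups each, of size at most $k/2$. Each of the nine blocks lies in a principal submatrix of order at most $k$. The norm of a $3\times3$ block matrix is at most three times the largest norm of a block. ∎

**Lemma 6.2.** *Assume (A) and fix $\epsilon\in(0,1/4)$. Let $M$ be a random symmetric matrix such that*
$$P(|x^TMx-m|>r)\le2e^{-(1+\epsilon)k\ell}$$
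*for every unit vector $x$. Then, with probability tending to one, $\overline\lambda_k(M)$ and $\underline\lambda_k(M)$ are within $r/(1-2\epsilon)$ of $m$.*

**Proof.** For each support $S$ of size $k$, take an $\epsilon$-net of its unit sphere with at most $(3/\epsilon)^k$ points. There are at most $e^{k\ell+O(k)}$ points in total. With probability tending to one, all of them satisfy $|x^TMx-m|\le r$. On that event, $\|M_{S,S}-mI\|\le r+2\epsilon\|M_{S,S}-mI\|$ for every $S$. ∎

**Proof of Proposition 4.1.** Constants $C$ depend only on $g$ and the bound in (4.2). All error terms are uniform in the time indices.

*Step 1: Parameters.* Define
$$\rho_0=1-\frac12\int_0^1(1-s)g(s)^2ds>0,\qquad\rho(s)=\rho_0+\frac12\int_0^sg(r)^2dr .$$
The function $\rho$ is nondecreasing and has integral $1$. Choose $0=s_0<\dots<s_k=1$ so that $\rho$ has integral $1/k$ on each $[s_{t-1},s_t]$. Set
$$\xi_t=\sqrt{s_t-s_{t-1}},\qquad\theta_{bt}=k\ell\,\xi_b\xi_t\,g(s_t)\quad(1\le t<b\le k).$$
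Since $k\xi_b^2\le1/\rho(s_{b-1})\le1/\rho_0$, we have $|\theta_{bt}|\le C\ell$ and
$$\frac1{2k\ell^2}\sum_{t<b}\theta_{bt}^2\le\frac{\rho(s_{b-1})-\rho_0+o(1)}{\rho(s_{b-1})}\le1-\frac{\rho_0}{\rho(1)}+o(1).$$
We can therefore fix $\eta>0$, depending only on $g$, such that eventually
$$\frac{(1+\eta)^3}{2k\ell}\sum_{t<b}\theta_{bt}^2\le(1-2\eta)\ell\qquad\text{for all }b. \tag{6.3}$$

Take $\omega=e^{-\eta\ell}$ in the definition of admissibility, and put $\gamma=\max\{\ell^{-7},(k\ell^{12})^{-1/4}\}$. Assumption (A) gives
$$\gamma\ell^6\to0,\qquad\gamma^2k\to\infty .$$
By Lemma 6.1, truncation at level $\gamma$ satisfies
$$N(K-K')+N(M-M')=o(\ell^{-2}). \tag{6.4}$$

Introduce the multilinear forms
$$\begin{aligned}
F_1(\pi,\pi')&=\frac1k\sum_{a,c}\pi(a)\pi'(c)\,M_{ac}K_{ac},\\
F_2(\pi,\pi',\pi'')&=\frac1k\sum_{a,a',c}\pi(a)\pi'(a')\pi''(c)\,M_{aa'}K_{ac}K_{a'c},\\
F_3(\pi,\pi',\pi'')&=\frac1k\sum_{a,c,c'}\pi(a)\pi'(c)\pi''(c')\,K_{ac}^2K_{ac'}^2 .
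\end{aligned}$$
Note that $F_2$ is symmetric in its first two arguments. Fixing $a$ and using the definition of $N$ shows that, for admissible arguments,
$$|F_i|\le N(M)N(K)^i\,|\pi|/k\qquad(i=1,2). \tag{6.5}$$

Let $u$ be the constant weight $(1-\ell^{-3})k/(2p)$. Expanding the trace in $\mathcal E$, and using (6.5) to account for the factor $1-\ell^{-3}$, we get
$$\mathcal E=\frac{\operatorname{tr}M}p+2\ell F_1(u,u)\int_0^1(1-s)g\,ds+\ell^2F_2(u,u,u)\int_0^1(1-s)^2g^2ds+o(1). \tag{6.6}$$
By (6.4), and the proof of (6.5) applied to one factor at a time, replacing $K$ by $K'$ changes (6.6) by $o(1)$. We make this replacement. From now on we use only that
$$N(K)+N(M)\le C,\qquad|K_{ac}|\le\gamma,\qquad V(a,u)\le1/\ell,$$
where $V(a,\pi)=\sum_c\pi(c)K_{ac}^2$, together with (6.4) for $M$.

*Step 2: Construction.* We define weights $\pi_b^t$ for $0\le t<b\le k$, starting from $\pi_b^0=u$. Write $E_t$ for conditional expectation given the first $t$ draws.

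At time $t$, draw $J_t=c\in\Omega$ with probability $\pi_t^{t-1}(c)/k$, and put $J_t=0$ with the remaining probability. Let
$$\bar J_t=E_{t-1}J_t,\qquad D_t=J_t-\bar J_t,\qquad Y_t(a)=a^TKD_t .$$
For $b>t$, define the *active part* $\sigma_b^t$ as follows. Set $\sigma_b^t(a)=\pi_b^{t-1}(a)$ if
$$\pi_b^{t-1}(a)\le\frac\omega2,\qquad|\pi_b^{t-1}|\le\Big(1-\frac1{2\ell^3}\Big)k,\qquad V(a,\pi_t^{t-1})\le\frac{1+\eta}\ell, \tag{6.7}$$
and set $\sigma_b^t(a)=0$ otherwise. This weight is determined by the first $t-1$ draws. Update by
$$\pi_b^t(a)=\pi_b^{t-1}(a)+\theta_{bt}\,\sigma_b^t(a)Y_t(a). \tag{6.8}$$

We have $|Y_t|\le2\gamma$, so $|\theta_{bt}Y_t|=o(\ell^{-5})$. The first two conditions in (6.7) then show by induction that all weights are admissible. In particular, the draws are well defined. Each $\pi_b^t(a)$ is a martingale in $t$. Finally, put
$$x=\sum_{t=1}^k\xi_tJ_t .$$

We record some estimates, valid for every admissible $\pi$. The column bound for $K$ gives $\|Y_t\|_\pi\le C$. Bounding variances by second moments and using (6.1) gives
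$$kE_{t-1}Y_t(a)^2\le V(a,\pi_t^{t-1})\le C,\qquad kE_{t-1}\Big(\sum_a\pi(a)f(a)Y_t(a)\Big)^2\le C\|f\|_\pi^2. \tag{6.9}$$
Define
$$R(a,c)=kE_{t-1}[Y_t(a)Y_t(c)],\qquad R(a,a',c)=kE_{t-1}[Y_t(a)Y_t(a')Y_t(c)].$$
For any random variable $W$, Cauchy–Schwarz and duality in (6.9) give $\|kE_{t-1}[WY_t(\cdot)]\|_\pi^2\le CkE_{t-1}W^2$. Taking $W=Y_t(a)$ and $W=Y_t(a)Y_t(a')$ yields
$$\|R(a,\cdot)\|_\pi\le C,\qquad\|R(a,a',\cdot)\|_\pi\le C\gamma. \tag{6.10}$$

*Step 3: The three forms are nearly conserved.* We claim that, for any indices $b_1,b_2,b_3>t$, not necessarily distinct,
$$EF_i(\pi_{b_1}^t,\dots)=F_i(u,\dots,u)+o(\ell^{-2})\qquad(i=1,2), \tag{6.11}$$
$$EF_3(\pi_{b_1}^t,\pi_{b_2}^t,\pi_{b_3}^t)=F_3(u,u,u)+O(\ell^2\gamma). \tag{6.12}$$
The proof also allows arguments to be held fixed at $u$. By (6.4) and (6.5), we may assume in this step that $|M_{ac}|\le\gamma$.

Insert (6.8) into one of the forms $F$. The terms linear in $Y_t$ have conditional mean zero, so the conditional expected increment is
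$$\frac1k\sum_{|I|\ge2}\Big(\prod_{i\in I}\theta_{b_it}\Big)F^I .$$
Here $I$ is a set of arguments. The quantity $F^I$ is the sum defining $F$, taken with admissible weights, with its summand multiplied by $R$ evaluated at the variables in $I$. We bound these quantities in turn.

For $F_1$, the row bounds and (6.10) give
$$\sum_c\pi'(c)|M_{ac}K_{ac}R(a,c)|\le C\gamma$$
for each $a$. Hence $|F_1^I|\le C\gamma$.

For $F_3$, we may assume by symmetry that $I$ contains the variable $c$. Summing over $c$ first gives
$$\sum_c\pi'(c)K_{ac}^2|R(\dots,c)|\le\gamma\,\|K_{a\,\cdot}\|_{\pi'}\|R(\dots,\cdot)\|_{\pi'} .$$
The remaining sum, including the factor $1/k$, is at most $C$. Thus $|F_3^I|\le C\gamma$ if $|I|=2$, and $|F_3^I|\le C\gamma^2$ if $|I|=3$.

For $F_2$, suppose first that $I$ corresponds to $a,c$. Put $U_{ac}=\sum_{a'}\pi'(a')M_{aa'}K_{a'c}$. By (6.1), $\|U_{a\,\cdot}\|_{\pi''}\le C$, and so
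$$\sum_c\pi''(c)|K_{ac}R(a,c)U_{ac}|\le C\gamma .$$
The other two pairs are treated in the same way: sum first over the variable outside $I$, and bound the entry joining the two variables in $I$ by $\gamma$.

If $|I|=3$, then $F_2^I$ is the conditional expectation of
$$\sum_{a,a'}\pi(a)\pi'(a')\,\big[M_{aa'}Y_t(a)Y_t(a')\big]\Big[\sum_c\pi''(c)K_{ac}K_{a'c}Y_t(c)\Big].$$
The first bracket has squared norm at most $C\gamma^2$ in $L^2(\pi\otimes\pi')$. By (6.1) and the column bound, the squared norm of the second is at most
$$C\sum_{a,c}\pi(a)\pi''(c)K_{ac}^2Y_t(c)^2\le C .$$
Hence $|F_2^I|\le C\gamma$ in this case too.

There are at most $k$ steps and $|\theta_{bt}|\le C\ell$. The total expected change is therefore $O(\ell^3\gamma)$ for $F_1$ and $F_2$, and $O(\ell^2\gamma+\ell^3\gamma^2)$ for $F_3$. This proves (6.11) and (6.12).

*Step 4: Almost all weight is active.* We claim that
$$k^{-1}E\,|\pi_b^{t-1}-\sigma_b^t|=o(\ell^{-2})\qquad(t<b). \tag{6.13}$$
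We bound separately the contribution from the failure of each condition in (6.7).

For the first condition, fix $a$ and put $w_t=\pi_b^t(a)/u$. This quantity changes only when (6.7) holds, in which case $E_{t-1}Y_t(a)^2\le(1+\eta)/(k\ell)$. Since $\theta_{bt}Y_t=o(1)$ uniformly, Taylor's formula gives
$$E_{t-1}w_t^{1+\eta}\le w_{t-1}^{1+\eta}\exp\Big\{\frac{\eta(1+\eta)^3\theta_{bt}^2}{2k\ell}\Big\}.$$
By (6.3), $Ew_t^{1+\eta}\le e^{\eta(1-2\eta)\ell}$. Failure of the condition implies $w_{t-1}>e^{(1-\eta)\ell}$, and
$$E\big[w_{t-1}\mathbf 1\{w_{t-1}>e^{(1-\eta)\ell}\}\big]\le e^{-\eta^2\ell}.$$
Since $|u|\le k$, the contribution to (6.13) is at most $e^{-\eta^2\ell}$.

For the second condition, the total mass $|\pi_b^t|$ is a martingale starting at $(1-\ell^{-3})k$. By (6.9) with $f=1$, each increment has variance at most $C\ell^2$. Chebyshev's inequality bounds the probability of failure by $C\ell^8/k=o(\ell^{-2})$.

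For the third condition, expand the square and apply (6.12) to each of the three terms to get
$$\frac1kE\sum_a\pi_b^{t-1}(a)\big(V(a,\pi_t^{t-1})-V(a,u)\big)^2\le C\ell^2\gamma .$$
When the condition fails, the difference in parentheses exceeds $\eta/\ell$. The contribution is thus at most $C\ell^4\gamma=o(\ell^{-2})$. This proves (6.13).

Combining (6.5), (6.11) and (6.13), we obtain for $b,b'>t$
$$\begin{aligned}
EF_1(\sigma_b^t,\pi_t^{t-1})&=F_1(u,u)+o(\ell^{-2}),\\
EF_2(\sigma_b^t,\sigma_{b'}^t,\pi_t^{t-1})&=F_2(u,u,u)+o(\ell^{-2}).
\end{aligned} \tag{6.14}$$

*Step 5: The quadratic form.* For $b>t$, the martingale property gives $E_tJ_b=k^{-1}\sum_a\pi_b^t(a)a$. Hence $Ex=0$, and the martingale differences of $x$ are
$$d_t:=E_tx-E_{t-1}x=\xi_t\Big(D_t+\ell g(s_t)\sum_{b>t}\xi_b^2z_{bt}\Big),\qquad z_{bt}=\sum_a\sigma_b^t(a)Y_t(a)\,a .$$
By orthogonality, $E\,x^TMx=\sum_tE\,d_t^TMd_t$. We also have
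$$E_{t-1}D_tD_t^T=\frac1k\sum_c\pi_t^{t-1}(c)\,cc^T-\bar J_t\bar J_t^T .$$
By (6.1), $|\bar J_t^TM\bar J_t|\le C/k$, and the functions $a\mapsto a^TK\bar J_t$ and $a\mapsto a^TM\bar J_t$ have norm at most $C/\sqrt k$ for every admissible weight. Therefore
$$\begin{aligned}
E\,D_t^TMD_t&=(1-\ell^{-3})\operatorname{tr}M/p+O(1/k),\\
E\,z_{bt}^TMD_t&=EF_1(\sigma_b^t,\pi_t^{t-1})+O(1/k),\\
E\,z_{bt}^TMz_{b't}&=EF_2(\sigma_b^t,\sigma_{b'}^t,\pi_t^{t-1})+O(1/k).
\end{aligned}$$
Since $\sum_{b>t}\xi_b^2=1-s_t$, it follows from (6.14) that $E\,x^TMx$ equals
$$\sum_t\xi_t^2\Big\{\frac{\operatorname{tr}M}p+2\ell(1-s_t)g(s_t)F_1(u,u)+\ell^2(1-s_t)^2g(s_t)^2F_2(u,u,u)\Big\}+o(1).$$
Replacing the Riemann sums by integrals costs $O(\ell^2/k)$. By (6.6), $E\,x^TMx=\mathcal E+o(1)$.

The construction of $x$ does not involve $M$, so this conclusion also holds for $M=I$. The truncation of $I$ is zero, and hence $N(I)=o(\ell^{-2})$. Equations (6.5) and (6.6) now give $E\|x\|^2=1+o(1)$. Finally, (4.3) follows by taking expectations in
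$$\underline\lambda_k(M)\|x\|^2\le x^TMx\le\overline\lambda_k(M)\|x\|^2 .\qquad∎$$

### 6.2 Proofs for the Results in Section 2.1

**Proof of Theorem 2.** Suppose that, along a subsequence, $\mu>0$ and
$$\overline\lambda_k(M)-\underline\lambda_k(M)\le(4-c)\mu\sqrt{k\ell}$$
for some $c>0$. After scaling and adding a multiple of $I$, we may assume that $\mu\sqrt{k\ell}=1$ and $\overline\lambda_k(M)=-\underline\lambda_k(M)\le2$. By Lemma 6.1(iii), $\|M\|_{[k]}\le6$. The off-diagonal part $H$ of $M$ then satisfies $\|H\|_{[k]}\le8$.

Fix $\epsilon\in(0,1)$ and choose a set $S$ of indices maximizing
$$\sum_{i,j\in S}H_{ij}^2-(1-\epsilon)\mu^2|S|^2 .$$
Comparison with the full index set shows that the maximum is at least $\epsilon\mu^2p^2$. Every row of $H$ has squared norm at most $64p/k=64\mu^2\ell p$. Thus $q=|S|\ge\epsilon p/(64\ell)$. In particular, $\ell'=\log(q/k)\sim\ell$, and $(q,k)$ satisfies (A).

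Removing an index $i$ from $S$ cannot increase the objective. Hence, eventually,
$$r_i^2:=\frac1q\sum_{j\in S}H_{ij}^2\ge(1-\epsilon)\Big(1-\frac1{2q}\Big)\mu^2\ge(1-\epsilon)^2\mu^2\qquad(i\in S).$$
Define $K_{ij}=H_{ij}/(r_i\sqrt{k\ell'})$ for $i,j\in S$. Then $K$ and $M_{S,S}$ satisfy (4.2) in dimension $q$.

Apply Proposition 4.1 with $g\equiv2-\epsilon$ and with $g\equiv-(2-\epsilon)$. Both functions satisfy (4.1). When we subtract the two values of $\mathcal E$, the terms even in $g$ cancel, and
$$\begin{aligned}
\overline\lambda_k(M)-\underline\lambda_k(M)&\ge2(2-\epsilon)\frac{k\ell'}{q^2}\sum_{i,j\in S}M_{ij}K_{ij}-o(1)\\
&=2(2-\epsilon)\frac{\sqrt{k\ell'}}q\sum_{i\in S}r_i-o(1)\\
&\ge2(2-\epsilon)(1-\epsilon)-o(1).
\end{aligned}$$
This is a contradiction for small $\epsilon$. ∎

**Proof of Theorem 1.** For the lower bound it suffices to consider matrices with $\delta=\delta_k(A)\to0$. The matrix $M=A^TA$ has rank at most $n$, so
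$$\sum_{i\ne j}M_{ij}^2\ge\frac{(\operatorname{tr}M)^2}n-\sum_iM_{ii}^2\ge\frac{(1-\delta)^2p^2}n-(1+\delta)^2p .$$
Since $\limsup n/p<1$, the right side is $(1-o(1))p^2(1/n-1/p)$. Now apply Theorem 2 and the inequality $2\delta\ge\overline\lambda_k(M)-\underline\lambda_k(M)$.

For the upper bound, let $A$ be the random matrix in the statement and let $x$ be a unit vector. By Lemma 2.2 of Dasgupta and Gupta (2003), the quantity
$$\lambda^{n/2}\Big(1+\frac{(1-\lambda)n}{p-n}\Big)^{(p-n)/2}$$
bounds $P(\|Ax\|^2\le\lambda)$ for $0<\lambda<1$, and $P(\|Ax\|^2\ge\lambda)$ for $1<\lambda<p/n$. At $\lambda=1\pm r$ with $r\to0$, its logarithm is
$$-(1+o(1))\frac{r^2}{4(1/n-1/p)}.$$
Apply Lemma 6.2 with $m=1$ and $r=2\sqrt{(1+2\epsilon)(1/n-1/p)k\ell}$, and let $\epsilon\to0$. ∎

**Proof of Theorem 3.** (i) Scale $A$ so that $\overline\lambda_k(A^TA)=1$. Its columns $A_j$ then have length at most $1$. Fix $\alpha\in(0,\beta)$ and $\epsilon\in(0,1)$ with $(1+\epsilon)\alpha<\beta$.

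We first select a large set of columns, almost all of which have small leverage. For nonempty $S$, put
$$\Sigma_S=\frac n{|S|}\sum_{j\in S}A_jA_j^T,\qquad\Phi(S)=\frac1n\log\det(\epsilon I+\Sigma_S).$$
Since $\operatorname{tr}\Sigma_S\le n$, we have $\log\epsilon\le\Phi(S)\le\log(1+\epsilon)$. Choose $S$ minimizing
$$\Phi(S)+\ell^{-1/2}\log(p/|S|),$$
and set $q=|S|$. Then $\log(p/q)=O(\sqrt\ell)$. Hence $\ell'=\log(q/k)\sim\ell$, and $(q,k)$ satisfies (A).

Let $W=(\epsilon I+\Sigma_S)^{-1}$ and $h_j=A_j^TWA_j$. The mean of $h_j$ over $S$ is $\bar h=n^{-1}\operatorname{tr}(W\Sigma_S)\le1$. Thus the set
$$S'=\{j\in S:h_j\le1+\epsilon\}$$
is nonempty. Write $|S'|=(1-f)q$, and let $\bar h'$ be the mean of $h_j$ over $S'$.

Concavity of $\log\det$ gives $\Phi(S')\le\Phi(S)+\bar h'-\bar h$. By minimality of $S$,
$$\bar h-\bar h'\le\ell^{-1/2}\log\frac1{1-f}.$$
Also $\bar h\ge(1-f)\bar h'+f(\bar h+\epsilon)$. Therefore $f\epsilon\le(1-f)(\bar h-\bar h')\le\ell^{-1/2}$, and $f\to0$.

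Let $A_S$ be the submatrix with columns in $S$, and let $\chi$ be the coordinate projection of $\mathbb R^S$ onto $\mathbb R^{S'}$. Define
$$Q=\frac nqA_S^TWA_S,\qquad K=\frac{q\sqrt\alpha}{k\ell'}\,\chi Q .$$
The nonzero eigenvalues of $Q$ are those of $W\Sigma_S$, so $0\preceq Q\preceq I$ and $(Q^2)_{ii}\le Q_{ii}=nh_i/q$. Thus, eventually,
$$\max_i\sum_jK_{ij}^2\le\frac{(1+\epsilon)\alpha nq}{(k\ell')^2}\le\frac q{k\ell'},\qquad\|K\|_{[k]}\le\frac{n\sqrt\alpha}{\epsilon k\ell'}=O(1).$$
So $K$ and $M=A_S^TA_S$ satisfy (4.2) in dimension $q$.

We have $A_SQ=A_S-\epsilon WA_S$. With $\|\cdot\|_F$ denoting the Frobenius norm,
$$\frac1q\|\epsilon WA_S\|_F^2=\frac{\epsilon^2}n\operatorname{tr}(W^2\Sigma_S)\le\frac\epsilon4,\qquad\frac1q\|A_S(I-\chi)Q\|_F^2\le f .$$
It follows that
$$q^{-1/2}\|A_S\chi Q-A_S\|_F\le\sqrt\epsilon/2+o(1). \tag{6.15}$$

For $\lambda\in(\lambda_-(\alpha),\lambda_+(\alpha))$, take
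$$g(s)=\frac{\lambda-1}{\sqrt\alpha\,(1+(\lambda-1)s)},\qquad\Gamma_s=\frac\lambda{1+(\lambda-1)s}.$$
Direct calculation gives
$$\int_0^1(1-s)g^2ds=\frac{\lambda-1-\log\lambda}\alpha<2,\qquad\int_0^1\Gamma_s^2\,ds=\lambda,\qquad B_s=I+(\Gamma_s-1)\chi Q .$$
In particular, $A_SB_s=\Gamma_sA_S+(\Gamma_s-1)(A_S\chi Q-A_S)$. Put $d=\|A_S\|_F^2/q\le1$. By (6.15),
$$|\mathcal E-\lambda d|\le C_\lambda\sqrt\epsilon+o(1),$$
where $C_\lambda$ depends only on $\lambda$.

Apply (4.3) with two such values $\lambda_1<1<\lambda_2$. The number $d$ is the same for both, so
$$\underline\lambda_k(A^TA)\le\lambda_1d+C_{\lambda_1}\sqrt\epsilon+o(1),\qquad\lambda_2d\le1+C_{\lambda_2}\sqrt\epsilon+o(1).$$
Eliminating $d$ and letting $\epsilon\to0$ gives $\limsup\underline\lambda_k(A^TA)\le\lambda_1/\lambda_2$. Now let $\lambda_1\to\lambda_-(\alpha)$, $\lambda_2\to\lambda_+(\alpha)$ and $\alpha\to\beta$.

(ii) If $\delta_k(A)=\delta<1$, then
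$$\frac{1-\delta}{1+\delta}\le\frac{\underline\lambda_k(A^TA)}{\overline\lambda_k(A^TA)}.$$
Part (i) therefore gives $\liminf\delta^*\ge\delta(\beta)$.

Conversely, let $A$ have independent $N(0,1/n)$ entries. The Chernoff bound for the chi-square distribution gives, for unit $x$ and $\alpha>0$,
$$P\big(\|Ax\|^2\notin[\lambda_-(\alpha),\lambda_+(\alpha)]\big)\le2e^{-n\alpha}.$$
Take $\alpha=(1+\epsilon)\beta_n$ and apply Lemma 6.2 with the midpoint and half-length of this interval. For bounded $\beta_n$, the half-length is $O(\sqrt{\beta_n})$ and $\lambda_\pm(\alpha)-\lambda_\pm(\beta_n)=O(\epsilon\sqrt{\beta_n})$. Since $\epsilon$ is arbitrary,
$$\lambda_-(\beta_n)-o_P(\sqrt{\beta_n})\le\underline\lambda_k(A^TA)\le\overline\lambda_k(A^TA)\le\lambda_+(\beta_n)+o_P(\sqrt{\beta_n}). \tag{6.16}$$
Multiplying $A$ by $\sqrt{2/(\lambda_+(\beta)+\lambda_-(\beta))}$ completes the proof. ∎

**Proof of Corollary 2.1.** The zero matrix shows that $\delta^*\le1$. Adding zero rows shows that $\delta^*$ is nonincreasing in $n$. For each fixed $\beta$, eventually $n\le\lceil k\ell/\beta\rceil$, so Theorem 3 gives $\liminf\delta^*\ge\delta(\beta)$. Let $\beta\to\infty$. ∎

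### 6.3 Proofs for the Results in Sections 2.2 and 3

**Proof of Theorem 4.** The bounds (6.16) hold for the Gaussian matrix, also when $\beta=0$. Since $\log p=\ell+\log k=o(k\ell)$, its columns satisfy
$$\max_j\big|\|A_j\|^2-1\big|=O_P\big(\sqrt{(\log p)/n}\big)=o_P(\sqrt{\beta_n}).$$
Thus (6.16) remains true after the columns are normalized.

The normalized columns are independent and uniform on the sphere, as are the vectors $X_j/\|X_j\|$. Centering $X_j$ before normalizing gives a uniform unit vector in a fixed subspace of dimension $n-1$, and replacing $n$ by $n-1$ does not affect (6.16). Hence (6.16) holds for all three matrices $\Psi$.

If $\beta>0$, the reverse bounds follow by combining (6.16) with Theorem 3(i).

If $\beta=0$, the diagonal entries of $\Psi$ tend to $1$ uniformly in probability and $\operatorname{rank}\Psi\le n=o(p)$. As in the proof of Theorem 1,
$$\overline\lambda_k(\Psi)-\underline\lambda_k(\Psi)\ge(4-o_P(1))\sqrt{\beta_n}.$$
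Since $\lambda_\pm(\beta_n)=1\pm(2+o(1))\sqrt{\beta_n}$, both outer inequalities in (6.16) are asymptotic equalities. ∎

**Proof of Corollary 3.1.** By Theorem 3 and monotonicity in $n$, the least $n$ is asymptotic to $k\ell/\beta$, where $\delta(\beta)=\delta$. At this value of $\beta$,
$$\frac{\lambda_+}{\lambda_-}=\frac{1+\delta}{1-\delta},\qquad\lambda_+-\lambda_-=\log\frac{\lambda_+}{\lambda_-}.$$
Solving shows that $\lambda_-$ is the number $\lambda$ in the statement, and hence $2\beta=\lambda-1-\log\lambda$. ∎
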